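\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\D{\Delta}\def\n{\nabla}\def\p{\partial}\def\e{\epsilon}
\def\cD{\mathcal D}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cV{\mathcal V}
\def\ind{\operatorname{ind}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1.}}

\title[Bubbling profiles and degree for Toda systems]
{Bubbling profiles and topological degree\\ for Toda systems of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $A=(a_{ij})$ be the Cartan matrix of a complex simple Lie algebra
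$\mathfrak g$ of rank $N$. We study the two-dimensional Toda system
\begin{equation}\label{toda}
-\D u_i=\sum_{j=1}^N a_{ij}\nu_j,\qquad \nu_j=|z|^{2\gamma_j}h_je^{u_j},
\end{equation}
with positive coefficients $h_j$ and fixed source strengths $\gamma_j>-1$.
For $N=1$ it is the Liouville equation. For $\mathfrak g=\mathfrak{sl}_{N+1}$
it is the $SU(N+1)$ system of non-Abelian Chern--Simons theory.

For the Liouville equation, Li \cite{Li} proved that a bubbling solution stays
at bounded distance from a standard bubble on a disk of fixed size. Jost, Lin
and Wang \cite[Theorem 1.3]{JLW} obtained such an estimate for $SU(3)$ when the
sequence is \emph{fully bubbling}, meaning that after one rescaling all
components converge to an entire solution. Finer error terms and the extension
to $SU(N+1)$ with a source are given in \cite{LWZhao,LWZ}, under the same
assumption. Without it, bubbles can form towers and clusters at many scales,
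and profiles are known in special regimes, mainly for $SU(3)$; see
\cite{WZ,L1,L2}. We prove an estimate for every sequence of bounded mass and
every $\mathfrak g$. We then compute the Leray--Schauder degree in all ranks,
which is the application envisaged in \cite{JLW}.

Let $E_i,F_i,H_i$ be Chevalley generators and $\alpha_i$ the simple roots, with
$a_{ij}=\alpha_i(H_j)$. We identify $x\in\R^N$ with $\sum x_jH_j$. Then
$\alpha_i(x)=(Ax)_i$, the fundamental weights are $\omega_i(x)=x_i$, and the
coroot lattice is $\Z^N$. The Weyl group $W$ preserves an inner product
$(x,y)=\sum c_ia_{ij}x_iy_j$ with $c_i>0$. Put $\N=\{0,1,\dots\}$ and
\[
U=A^{-1}u,\qquad \hat\gamma=A^{-1}\gamma,\qquad
\mu_0=A^{-1}(1,\dots,1),\qquad \mu=\mu_0+\hat\gamma ,
\]
and define the finite set
\[
\cM(\gamma)=\{m\in[0,\infty)^N:\ \mu-m\in W\mu+\Z^N,\ \ (m,m)=2(m,\mu)\}.
\]

Let $\Sigma$ be a closed connected Riemann surface with a metric of area one
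and Green function $G$. Let $S\subset\Sigma$ be a finite set of sources with
strengths $\gamma_p\in(-1,\infty)^N$. For $\rho_j>0$ and positive Lipschitz
$h_j$, consider
\begin{equation}\label{mf}
-\D u_i=\sum_j a_{ij}\rho_j\Big(\frac{h_j^*e^{u_j}}{\int_\Sigma h_j^*e^{u_j}}-1\Big),
\qquad \int_\Sigma u_i=0,
\end{equation}
where $h_j^*=h_j\exp\big(-4\pi\sum_{p\in S}\gamma_{pj}G(\cdot,p)\big)$. Let
$\Gamma_i$ be the set of $i$-th coordinates of points of
$\N^N+\sum_{p\in S}\cM(\gamma_p)$. It is discrete, and it equals $\N$ if there
are no sources or all strengths are integers.

\begin{theorem}\label{compact}
The solutions of \eqref{mf} are uniformly bounded as long as $\rho$ stays in a
compact subset of $\{\rho_i>0,\ \rho_i\notin4\pi\Gamma_i\text{ for all }i\}$ and
the $\log h_i$ are bounded in the Lipschitz norm.
\end{theorem}

Bounds of this kind were obtained in \cite{JLW,LWYZ} for rank two and in
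\cite{LYZ} for types $A,B,C,G_2$; see also \cite{KLN} for $D_4$ and $F_4$. We
know of no earlier result with variable coefficients for $E_6,E_7,E_8$.

Theorem \ref{compact} rests on a local result. Let $u^k\in C(\overline B_2)$
solve \eqref{toda} in the disk $B_2$ with coefficients $h^k$. Write
$\ell(r)=\log(12/r)$ and assume, with $\Lambda$ independent of $k$, that
\begin{enumerate}
\item[(1)] $\int_{B_2}\nu^k_i\le\Lambda$;
\item[(2)] $\Lambda^{-1}\le h_i^k\le\Lambda$ and
$|h^k_i(x)-h^k_i(y)|\le\Lambda/\ell(|x-y|)$.
\end{enumerate}
Some consequences also use
\begin{enumerate}
\item[(3)] $\operatorname{osc}_{\p B_2}u_i^k\le\Lambda$ and $|\n h_i^k|\le\Lambda$.
\end{enumerate}
Along a subsequence the measures $\nu_i^k$ converge weakly. Let $4\pi m_i$ be
the atom of the limit at $0$; we call $m$ the blow-up value. Let $\cH_i^k$ be
the harmonic function with the same boundary values as $U_i^k$. Our main
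theorem is the following.

\begin{theorem}\label{main}
Assume $(1)$ and $(2)$. Along a subsequence there are constants $r_0,C>0$ and
finitely many numbers $s_{ia}\in[0,1)$, all independent of $k$, and polynomials
$P^k_{ia}$, such that
\begin{equation}\label{prof}
\Big|U_i^k-\cH_i^k+\log\sum_a|z|^{2s_{ia}}|P_{ia}^k(z)|^2\Big|\le C
\quad\text{in }B_{r_0}.
\end{equation}
The polynomial $P^k_{i1}$ is monic, its roots tend to $0$, and
$s_{i1}+\deg P^k_{i1}=m_i$. The other $P_{ia}^k$ tend to zero and satisfy
$s_{ia}+\deg P^k_{ia}<m_i$. Each $s_{ia}$ is the fractional part of
$(\omega_i-\lambda)(\hat\gamma)$ for a weight $\lambda$ of the $i$-th
fundamental representation.

If the $\gamma_j$ are integers, in particular if there is no source, then
$m_i\in\N$, and there are $p^k_{il}\to0$ and $0<\e^k_{il}\to0$ with
\begin{equation}\label{prod}
\Big|U_i^k-\cH_i^k+\sum_{l=1}^{m_i}\log\big((\e^k_{il})^2+|z-p^k_{il}|^2\big)\Big|
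\le C\quad\text{in }B_{r_0}.
\end{equation}
\end{theorem}

If the boundary oscillation is bounded, $\cH_i^k$ may be replaced by a constant.
Then, without a source, each $U_i^k$ is a sum of standard Liouville bubbles up
to a bounded error, however the blow-up occurs. The assertion $m_i\in\N$ extends
the quantization theorem of Li and Shafrir \cite{LS} to all Toda systems with
coefficients as in (2). The estimate of \cite{JLW} is a special case.

\begin{corollary}\label{full}
Assume $(1)$--$(3)$. Let $\e_k\to0$ and $x_k\to0$, with $x_k=0$ unless
$\gamma=0$. Suppose that
$v_i^k(y)=u_i^k(x_k+\e_ky)+2(1+\gamma_i)\log\e_k$ converges locally uniformly
to $v_i^0$ for every $i$. Then, along a subsequence, $|v^k-v^0|\le C$ for
$|x_k+\e_ky|<r_0$.
\end{corollary}

We do not recover the $O(\e_k(1+|y|))$ error of \cite{LWZhao,LWZ}. On the other
hand, the Appendix shows that three natural strengthenings of Theorem
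\ref{main} are false.
\begin{itemize}
\item The modulus of continuity in (2) cannot be weakened, even for $N=1$.
\item The profile cannot in general be taken to be an entire solution, even for
$SU(3)$ with constant coefficients and $m=(2,2)$.
\item Under (3) we prove $m\in\cM(\gamma)$, but $m$ need not have the form
$\mu-w\mu$ with $w\in W$. Nie \cite{Nie} proved that it has this form for
constant coefficients. We give an $SU(8)$ counterexample with $h^k\to1$ in
$C^1$. Coefficients bounded in $C^3$, as in \cite{LYZ}, remain undecided.
\end{itemize}

Finally, let $d_\rho$ be the Leray--Schauder degree of \eqref{mf}. With
$x^m=\prod x_i^{m_i}$, set
\[
\cD_\mu(x)=\sum_{w\in W}\det w\;x^{\mu-w\mu}.
\]
By Weyl's denominator formula, $\cD_{\mu_0}=\prod_\beta(1-x^\beta)$, where
$\beta$ runs over the positive coroots. Put $\mu_p=\mu_0+A^{-1}\gamma_p$.

\begin{theorem}\label{degree}
If $\rho_i\notin4\pi\Gamma_i$ for all $i$, then $d_\rho$ is the sum of the
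coefficients of those $x^m$ with $4\pi m_i<\rho_i$ for all $i$ in the series
\[
\cD_{\mu_0}(x)^{\chi(\Sigma)-|S|}\prod_{p\in S}\cD_{\mu_p}(x).
\]
In particular, if $\Sigma$ has positive genus and all $\gamma_{pi}\in\N$, then
\eqref{mf} has a solution whenever no $\rho_i$ lies in $4\pi\N$.
\end{theorem}

For $SU(N+1)$ without sources, the degree on
$\prod_i(4\pi m_i,4\pi m_i+4\pi)$ is therefore the coefficient of $x^m$ in
\[
\prod_{i}(1-x_i)^{-1}\prod_{i\le j}(1-x_ix_{i+1}\cdots x_j)^{\chi(\Sigma)}.
\]
For $N=1$ the formula is due to Chen and Lin \cite{CL}. For $SU(3)$ it was
recently proved by Lee, Li, Wei, Yang and Zhang \cite{L1,L2} through shadow
systems and wall crossing; their exceptional set for non-integer strengths is
described differently. Existence for $SU(3)$ in positive genus goes back to
\cite{BJMR}. Our proof constructs no bubbling solutions. It localizes the degree
at the critical points of a Morse function. Interpolation of Green operators and
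a product formula also appear in \cite{HWZ}, for $SU(3)$ on surfaces with
boundary, and symmetry was used to study the degree in \cite{MR}.

Section 2 contains preliminary estimates. In Section 3 we perturb the flat
connection of \cite{JW,JLW} and construct uniformly bounded holomorphic frames.
Theorem \ref{main} is proved in Section 4, Corollary \ref{full} and Theorem
\ref{compact} in Section 5, and Theorem \ref{degree} in Section 6. We pass to
subsequences without comment. The notation $f\asymp g$ means that $f/g$ lies
between positive constants independent of $k$.

\section{Basic estimates}

Let $u$ be one solution satisfying (1) and (2). Constants depend only on
$A,\gamma,\Lambda$. Put $\nu=\sum\nu_i$ and $D=B_{3/2}$. We identify densities
with measures.

Since $a_{ij}\le0$ for $i\ne j$, the function $w=\log(\nu_i/h_i)$ satisfies
$-\D w\le2\Lambda e^w$ away from $0$. Hence there is $\e_0>0$ such that
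\begin{equation}\label{eps}
0\notin B_r(p)\subset B_2,\quad\nu(B_r(p))\le\e_0\quad\Longrightarrow\quad
\nu\le Cr^{-2}\ \text{ in }B_{r/2}(p).
\end{equation}
This is the argument of Brezis and Merle. After scaling, let $v$ be the
Dirichlet potential of $2\Lambda e^w$. The subharmonic function $w-v$ is locally
bounded above, and $e^v$ is bounded in $L^2$ by \cite[Theorem 1]{BM}. So $e^w$
is bounded in $L^2_{loc}$, and $w$ is locally bounded above.

\begin{lemma}\label{select}
There is a set $Z\subset\overline D$ with $0\in Z$ and $|Z|\le C$ such that
$\nu\le Cd^{-2}$ in $D$, where $d=\operatorname{dist}(\cdot,Z)$.
\end{lemma}

\begin{proof}
For $z\in\overline D$ let $r(z)$ be the largest $r\le1/2$ with
$\nu(B_r(z))\le\e_0$. This function is positive and continuous. Choose
$p_1,p_2,\dots$ successively, each minimizing $r$ among the points $p$ whose
disk $B_{r(p)}(p)$ misses the disks already chosen. Each disk has radius $1/2$
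or mass $\e_0$, so the process ends after boundedly many steps. Put
$Z=\{0,p_1,p_2,\dots\}$. For any $z$, the first chosen disk meeting
$B_{r(z)}(z)$ has radius at most $r(z)$. Thus $d(z)\le2r(z)$, and \eqref{eps}
applies to $B_{d(z)/2}(z)$.
\end{proof}

We replace $h_i$ by the smooth Shepard interpolant of its values on $Z$:
\[
\tilde h_i=\sum_{p\in Z}h_i(p)\chi_p,\qquad
\chi_p(w)=|w-p|^{-2}\Big/\sum_{q\in Z}|w-q|^{-2}.
\]

\begin{lemma}\label{pot}
For all $z\in D$,
\[
\int_D\ell(|z-w|)\big(|\tilde h_i-h_i|\,\nu+|\n\tilde h_i|\,\nu^{1/2}\big)(w)\,dw\le C.
\]
\end{lemma}

\begin{proof}
We have $\chi_p\le d/|w-p|$, and $r\ell(r)$ increases on $(0,4]$. So (2) gives
$|\tilde h_i-h_i|\le C/\ell(d)$. Where $|z-w|\ge d(w)/2$ we have
$\ell(|z-w|)\le2\ell(d(w))$, and the first term contributes at most $C\int\nu$.
Elsewhere $|z-w|<d(z)$ and $d(w)\asymp d(z)$. By Lemma \ref{select} the
contribution is then at most
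\[
\frac{C}{d(z)^2\ell(d(z))}\int_{B_{d(z)}}\ell(|y|)\,dy\le C .
\]
For the second term, differentiation gives
\[
\n\tilde h_i=\sum_{\{p,q\}\subset Z}(h_i(p)-h_i(q))\,\chi_p\chi_q\,
\n\log\frac{|w-q|^2}{|w-p|^2}.
\]
With $\delta=|p-q|$, the last gradient has length $2\delta/(|w-p||w-q|)$. If
$|w-p|\le|w-q|$, then $\chi_p\chi_q\le d/|w-q|$ and $3|w-q|\ge|w-p|+\delta$.
Therefore
\[
|\n\tilde h_i|\,\nu^{1/2}\le C\sum_{p\ne q}
\frac{k_{|p-q|}(w-p)}{\ell(|p-q|)},\qquad
k_\delta(y)=\frac{\delta}{|y|(|y|+\delta)^2}.
\]
Now $\int_\C k_\delta=2\pi$ and $\ell(r)\le\ell(\delta)+\log^+(\delta/r)$. By
scaling, the convolution of $k_\delta$ with $\log^+(\delta/|\cdot|)$ is bounded
independently of $\delta$. So each summand contributes at most $C$.
\end{proof}

We also need a well-known symmetrized Pohozaev identity. Call a symmetric kernel
$\cK$ \emph{logarithmic} if it is smooth off the diagonal and differs from
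$-\frac1{2\pi}\log|x-y|$ by a smooth function in isothermal coordinates. Let $X$
be a smooth compactly supported vector field that vanishes at the sources.
Suppose that $\nu_i=\exp(\varphi_i+\sum_ja_{ij}\cK\nu_j)$ near its support,
where $\varphi_i$ is Lipschitz apart from the logarithms at the sources.
Multiply $\int\operatorname{div}(\nu_iX)=0$ by $c_i$, sum over $i$, and use the
symmetry of $c_ia_{ij}$. This gives
\begin{equation}\label{poh}
\sum_ic_i\int(\operatorname{div}X+X\varphi_i)\,d\nu_i
=-\frac12\sum_{i,j}c_ia_{ij}\iint(X_x+X_y)\cK\,d\nu_i(x)\,d\nu_j(y).
\end{equation}
The kernel on the right is bounded by $C\|X\|_{C^1}$.

\section{Connections and holomorphic frames}

Let $\n=d+\mathcal A$ be a unitary connection on $D^*\times\C^n$, where
$D^*=D\setminus\{0\}$ and $\mathcal A\in W^{1,p}_{loc}(D^*)$ for some $p>2$. Put
$R=[\n_z,\n_{\bar z}]$. A section $\sigma$ is holomorphic if
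$\n_{\bar z}\sigma=0$.

\begin{lemma}\label{frame}
Suppose that $\int_D\ell(|z-w|)|R(w)|\,dw\le K$ for all $z\in D$. Then there are
holomorphic sections $\sigma_1,\dots,\sigma_n$ on $D^*$ and $\beta_a\in[0,1]$
such that
\begin{equation}\label{equiv}
e^{-K-1}\le\frac{|\sum_a\zeta_a\sigma_a(z)|^2}{\sum_a|z|^{2\beta_a}|\zeta_a|^2}\le e^{K+1}
\qquad(z\in D^*,\ 0\neq\zeta\in\C^n).
\end{equation}
\end{lemma}

\begin{proof}
First let $\mathcal A$ be smooth on a closed annulus $\Omega\subset D^*$ centered
at $0$. By Donaldson \cite[Theorem 1]{Do}, a holomorphic bundle over a compact
Riemann surface with nonempty boundary has a flat Hermitian metric with any
prescribed smooth boundary values. Let $|\cdot|_0$ be the flat metric on $\Omega$
that equals the standard one on $\p\Omega$.

A nonvanishing holomorphic section satisfies
$\p_z\p_{\bar z}|\sigma|^2=|\n_z\sigma|^2-\langle R\sigma,\sigma\rangle$, and
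hence $\D\log|\sigma|^2\ge-4|R|$. The continuous function
$\psi=\log\max\{|v|^2:|v|_0=1\}$ is locally the supremum of $\log|\sigma|^2$
over the unit parallel sections of the flat metric. Thus
\[
\psi(z)-\frac2\pi\int_\Omega\ell(|z-w|)|R(w)|\,dw
\]
is subharmonic, and it is nonpositive on $\p\Omega$. So $|v|^2\le e^K|v|_0^2$.
The same argument in the dual bundle gives $|v|_0^2\le e^K|v|^2$. The monodromy
of the flat metric is unitary. Choose a parallel orthonormal frame $\tau_a$ on
the universal cover that diagonalizes it, with eigenvalues
$e^{-2\pi\sqrt{-1}\beta_a}$. Then $\sigma_a=z^{\beta_a}\tau_a$ is single-valued,
and \eqref{equiv} holds on $\Omega$ with $K$ in place of $K+1$.

In general, exhaust $D^*$ by annuli. On each, approximate $\mathcal A$ in
$W^{1,p}$ by a smooth unitary connection, so closely that the hypothesis holds
with $K+1$. The resulting frames are locally bounded, hence bounded in
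$W^{1,p}_{loc}$ by the $\bar\p$-estimate. A subsequence converges to the
required frame.
\end{proof}

Fix $i$, and let $\mathbb V$ be the $i$-th fundamental representation. Give it
the inner product in which the $H_j$ are self-adjoint and $E_j^*=F_j$. Let $v_i$
be a unit highest weight vector.

\begin{lemma}\label{expo}
Let $d+\mathcal A^j$ be connections on $D^*\times\mathbb V$ as in Lemma
\ref{frame}, with the same $K$ and with exponents $\beta^j_a\to\beta_a$. Suppose
that $r_j\to0$ and
$r_j\mathcal A^j_{\bar z}(r_jz)\to\xi/(2\bar z)$ in $L^p_{loc}(\C^*)$, where
$\xi\in\R^N$. Then, modulo $\Z$ and with multiplicities, the $\beta_a$ are the
numbers $-\lambda(\xi)$, where $\lambda$ runs over the weights of $\mathbb V$.
\end{lemma}

\begin{proof}
The sections $r_j^{-\beta^j_a}\sigma^j_a(r_jz)$ subconverge locally uniformly on
$\C^*$. The limits $\sigma_a$ satisfy \eqref{equiv} and
$\p_{\bar z}\sigma_a+\xi\sigma_a/(2\bar z)=0$. The weight $\lambda$ component of
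$\sigma_a$, multiplied by $|z|^{\lambda(\xi)}$, is holomorphic on $\C^*$ and
bounded by $C|z|^{\beta_a+\lambda(\xi)}$. It therefore vanishes unless
$\beta_a+\lambda(\xi)\in\Z$. The $\sigma_a(1)$ form a basis, so the
multiplicities agree.
\end{proof}

\begin{proposition}\label{rep}
If $u$ satisfies $(1)$ and $(2)$, there are holomorphic functions $f_a$ on $D$
with
\[
C^{-1}e^{-U_i}\le\sum_a|z|^{2s_a}|f_a|^2\le Ce^{-U_i}\quad\text{in }D.
\]
The $s_a$ are the fractional parts of the numbers
$(\omega_i-\lambda)(\hat\gamma)$, and $C=C(A,\gamma,\Lambda)$.
\end{proposition}

\begin{proof}
Put $\phi=U+\hat\gamma\log|z|^2$ and
$b_j=\frac12\tilde h_j^{1/2}e^{\alpha_j(\phi)/2}$, so that
$\nu_j=h_je^{\alpha_j(\phi)}$. Define a unitary connection on
$D^*\times\mathbb V$ by
\begin{equation}\label{conn}
\n_{\bar z}=\p_{\bar z}+\tfrac12\phi_{\bar z}-\sum_jb_jE_j,\qquad
\n_z=\p_z-\tfrac12\phi_z+\sum_jb_jF_j .
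\end{equation}
Since $\phi_{z\bar z}=-\frac14\sum\nu_jH_j$, the Chevalley relations give
\[
R=\frac14\sum_j(\tilde h_j-h_j)e^{\alpha_j(\phi)}H_j
-\frac12\sum_jb_j\big((\log\tilde h_j)_zE_j+(\log\tilde h_j)_{\bar z}F_j\big).
\]
By Lemma \ref{pot}, Lemma \ref{frame} applies with $K\le C$.

As $r\to0$, the functions $U(rz)-U(0)$ and their Laplacians tend to zero locally
uniformly on $\C^*$. Hence $|z||\n U|\to0$ at the origin. Also $|z|b_j\to0$.
Lemma \ref{expo}, applied to this one connection, gives
$\beta_a\equiv-\lambda(\hat\gamma)$ modulo $\Z$.

Because $E_jv_i=0$, the section $e^{-\omega_i(\phi)/2}v_i$ is holomorphic. It
equals $\sum g_a\sigma_a$ with $g_a$ holomorphic on $D^*$, and \eqref{equiv}
gives
\[
e^{-U_i}\asymp\sum_a|z|^{2(\beta_a+\hat\gamma_i)}|g_a|^2.
\]
Absorb the integer part of $\beta_a+\hat\gamma_i$ into $g_a$ and call the result
$f_a$. Since $|z|^{s_a}f_a$ is bounded near $0$ and $s_a<1$, the function $f_a$
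is holomorphic in $D$.
\end{proof}

\section{The bubbling profile}

\begin{lemma}\label{poly}
Let $P:\C\to\C^n$ be a polynomial of degree $m$ whose leading coefficient has
norm one. There are $p_l\in\C$ and $\e_l\ge0$ such that
$|P(z)|\asymp\prod_{l=1}^m(\e_l+|z-p_l|)$ on $\C$, with constants depending only
on $m$.
\end{lemma}

\begin{proof}
We use induction on $m$; the case $m=0$ is trivial. Let $p_1$ minimize $|P|$,
put $c=|P(p_1)|$, and write $P=P(p_1)+(z-p_1)Q$. Then
$|P|\le c+|z-p_1||Q|\le3|P|$. The induction hypothesis for $Q$ gives
\[
|P(z)|\asymp\max\{c,g(z,0)\},\qquad
g(z,r)=\prod_{l=1}^m(r+\e'_l+|z-p_l|),
\]
with $\e_1'=0$. Let $r(z)$ be the least $r\ge0$ with $g(z,r)\ge c$, so that the
maximum equals $g(z,r(z))$. Since $g(z',r+|z-z'|)\ge g(z,r)$, the function $r$
is $1$-Lipschitz. Hence $r(z)+|z-p_l|$ and $r(p_l)+|z-p_l|$ agree within a
factor $2$. Take $\e_l=\e'_l+r(p_l)$.
\end{proof}

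\pf{Theorem \ref{main}} Fix $i$ and omit it from the notation.

\step1 The function $V^k=U^k-\cH^k\ge0$ is the Dirichlet Green potential of
$\nu^k$. Multiply the functions of Proposition \ref{rep} by a holomorphic
function of modulus $e^{\cH^k/2}$. We obtain
\[
e^{-V^k}\asymp\sum_a|z|^{2s_a}|f_a^k|^2\quad\text{in }D.
\]
The $f^k_a$ are bounded, so they converge locally uniformly to functions $f_a$.
The $V^k$ converge in $L^1$ and almost everywhere to the potential $V$ of the
limit measure. Thus $e^{-V}\asymp\sum|z|^{2s_a}|f_a|^2$ almost everywhere, and
not all $f_a$ vanish. The circle averages of $V$ are $(2m+o(1))\log(1/r)$ as
$r\to0$. Therefore
\[
m=\min_a\,(s_a+\operatorname{ord}_0f_a).
\]

\step2 Let the minimum be attained at $a=1$, and put
$n=\operatorname{ord}_0f_1$. Choose $r_0$ so that $f_1\neq0$ for
$0<|z|\le2r_0$. By Hurwitz's theorem, $|f_1^k|\asymp|P_1^k|$ on $B_{2r_0}$,
where $P_1^k$ is monic of degree $n$ and its roots tend to $0$.

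For $a>1$, let $j_a=0$ if $s_a\ge s_1$ and $j_a=1$ otherwise. Divide:
\[
f_a^k=z^{j_a}P_1^kQ_a^k+P_a^k,\qquad\deg P_a^k<n+j_a .
\]
Cauchy's formula on $|z|=2r_0$ shows that $Q_a^k$ is bounded on $B_{r_0}$ and
that $P_a^k$ converges. The limit is $0$, because
$\operatorname{ord}_0f_a\ge n+j_a$. Also $s_a+\deg P_a^k<s_1+n=m$. Finally,
\[
|z|^{s_a}|f^k_a-P_a^k|\le C|z|^{s_1}|P_1^k|\quad\text{on }B_{r_0}.
\]
Hence $\sum|z|^{2s_a}|f_a^k|^2\asymp\sum|z|^{2s_a}|P_a^k|^2$ there, which is
\eqref{prof}.

\step3 Each $\omega_i-\lambda$ is an integer combination of simple roots. So if
the $\gamma_j$ are integers, all $s_a$ vanish. Lemma \ref{poly}, applied to the
vector $(P_a^k)_a$, gives \eqref{prod}. This vector tends to $(z^m,0,\dots,0)$,
which forces $\e_l^k\to0$ and $p_l^k\to0$. The $\e_l^k$ are positive because
$U^k$ is finite.\qed

\section{Blow-up values and compactness}

The next result was known for type $A_N$; see \cite{LYZ}.

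\begin{proposition}\label{mass}
Under $(1)$--$(3)$, the blow-up value $m$ belongs to $\cM(\gamma)$.
\end{proposition}

\begin{proof}
By (3), $\n\cH^k$ is bounded on $B_1$. Apply \eqref{poh} with the Dirichlet
Green function and $X=\zeta(z/r)z$, where $\zeta$ is a cutoff supported in $B_2$
and equal to $1$ on $B_1$. The kernel in \eqref{poh} is bounded uniformly in
$r$. It equals $-\frac1{2\pi}+O(r)$ on $B_r\times B_r$ and is $O(\sqrt r)$
outside $B_{\sqrt r}\times B_{\sqrt r}$. Letting $k\to\infty$ and then $r\to0$,
we obtain $8\pi(m,\mu)=4\pi(m,m)$.

Next choose $r_k\to0$ so slowly that $r_k^2\nu_i^k(r_k\,\cdot)$ converges vaguely
to $4\pi m_i\delta_0$ on $\C$. By \eqref{eps}, these densities are locally
bounded on $\C^*$, so they tend to zero in $L^p_{loc}(\C^*)$. Green's formula
gives $r_kU^k_{\bar z}(r_kz)\to-m/\bar z$ locally uniformly there. So Lemma
\ref{expo} applies to the connections \eqref{conn} with $\xi=\hat\gamma-m$. Their
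exponents are the numbers $-\lambda(\hat\gamma)$ modulo $\Z$. It follows that
every fundamental character takes the same value at the points $\hat\gamma$ and
$\hat\gamma-m$ of the maximal torus $\R^N/\Z^N$ of the simply connected compact
group. These characters separate $W$-orbits, so
$\hat\gamma-m\in W\hat\gamma+\Z^N$. Since $w\mu_0-\mu_0\in\Z^N$, we get
$\mu-m\in W\mu+\Z^N$.
\end{proof}

\pf{Corollary \ref{full}} Put $Y^k=A^{-1}v^k$. By Theorem \ref{main},
\[
e^{-Y_i^k}\asymp\sum_a|y|^{2s_{ia}}|Q_{ia}^k(y)|^2
\]
on the stated region, where $Q^k_{ia}$ is a polynomial of the same degree as
$P^k_{ia}$. Local convergence bounds the coefficients, so we may pass to the
limit. Thus $e^{-Y_i^0}\asymp|y|^{2n_i}$ near infinity for some $n_i\le m_i$.
Equality holds exactly when the leading coefficient of $Q^k_{i1}$ has a nonzero
limit.

The function $v^0$ is an entire solution with constant coefficients and masses
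$4\pi n_i$. Finiteness of the masses gives $\alpha_i(n-\mu)>0$ for all $i$. The
blow-downs of $v^0$ satisfy (1)--(3) and have blow-up value $n$. Proposition
\ref{mass} now gives
\[
0=(m-\mu,m-\mu)-(n-\mu,n-\mu)=(m-n,m-n)+2(m-n,n-\mu).
\]
Both terms on the right are nonnegative, so $m=n$. Consequently $e^{-Y_i^k}$ and
$e^{-Y_i^0}$ are both comparable to $|y|^{2m_i}$ outside a fixed disk. Inside
that disk we have uniform convergence.\qed

\medskip
We state the next lemma in the generality needed in Section 6. The argument for
(c) is familiar in rank two; see \cite{LWYZ}.

\begin{lemma}\label{conc}
Let $\nu_i^k\rightharpoonup\nu_i^\infty$ be finite measures on a compact surface,
possibly disconnected or with boundary. Let $U_i^k=\cK^k\nu^k_i$, where the
$\cK^k$ lie on a fixed segment of logarithmic kernels. Suppose that near each
point $p$ of an open subset $\Omega$ of the interior, in an isothermal
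coordinate centered at $p$,
\[
\nu_i^k=t_i^k|z|^{2\gamma_{pi}}h_i^ke^{u_i^k}.
\]
Here $u^k=AU^k$, $\gamma_p=0$ outside a finite set, $\log h_i^k$ is bounded in
the Lipschitz norm, and the constants $t_i^k>0$ tend to $t_i<\infty$. Then:
\begin{enumerate}
\item[(a)] The atom of $(\nu_i^\infty)_i$ at $p\in\Omega$ lies in
$4\pi\cM(\gamma_p)$. In particular, there are finitely many nonzero atoms in
$\Omega$.
\item[(b)] $U^k$ is locally bounded in $\Omega$ away from these atoms. If
$t_i=0$, then $\nu_i^\infty$ is purely atomic in $\Omega$.
\item[(c)] If there is a nonzero atom in $\Omega$, then some $t_i=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a coordinate disk $B_3\subset\Omega$ around $p$. Let $V_i^k$ be the
potential of $\nu_i^k|_{B_3}$ for the kernel $-\frac1{2\pi}\log|x-y|$. Then
$U^k-V^k$ is bounded in $C^1(B_2)$. So $V^k+A^{-1}(\log t_i^k)_i$ is the
function $U$ of a solution of \eqref{toda} that satisfies (1) and (2), with
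uniformly Lipschitz coefficients. Since $V^k$ is bounded in $L^1(\p B_2)$, its
harmonic extension is bounded in $B_1$. By Theorem \ref{main}, near $p$,
\[
e^{-U_i^k}\asymp\sum_a|z|^{2s_{ia}}|P_{ia}^k|^2\longrightarrow|z|^{2m_i}.
\]
This gives the local bounds in (b). It also gives (3) on a small disk, so (a)
follows from Proposition \ref{mass}. The rest of (b) is then clear.

If all $t_i>0$, Fatou's lemma shows that $|z|^{2\gamma_{pi}-2\alpha_i(m)}$ is
integrable for each $i$. Hence $\alpha_i(m)<\alpha_i(\mu_p)$, and so
$(m,m)\le(m,\mu_p)=\frac12(m,m)$. Thus $m=0$.
\end{proof}

\pf{Theorem \ref{compact}} Put $I_i=\int_\Sigma h_i^*e^{u_i}$. We prove the bound
for the larger family
\begin{equation}\label{fam}
U_i=G\nu_i,\qquad\nu_i=t_ih_i^*e^{u_i},\qquad t_i=\frac{\rho_i}{s+I_i},
\end{equation}
where $s\ge0$ is bounded. For $s=0$ this is \eqref{mf}. Jensen's inequality
bounds $t_i$ from above. Suppose that a sequence of solutions is unbounded. By
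Lemma \ref{conc} there is an atom, so $t_i\to0$ for some $i$. Then
$I_i\to\infty$ and $\nu_i(\Sigma)-\rho_i\to0$. But the limit of $\nu_i$ is purely
atomic, with mass in $4\pi\Gamma_i$. This is a contradiction.\qed

\section{Existence: the degree formula}

We write $\ind(T,\cO)$ for the fixed point index of a completely continuous map
whose fixed points in the open set $\cO$ form a compact set. We use its
additivity, homotopy, product and commutativity properties \cite{GD}. The degree
$d_\rho$ is the index on $C(\Sigma,\R^N)$ of the map defined by \eqref{fam} with
$s=0$. By Theorem \ref{compact}, it does not depend on $h$. The following fact
is classical; see \cite{IV}.

\begin{lemma}\label{circle}
Let $S^1$ act continuously by linear isometries on a Banach space, with fixed
subspace $X_0$. If $T$ is equivariant and $\cO$ is invariant, then
$\ind(T,\cO)=\ind(T|_{X_0},\cO\cap X_0)$.
\end{lemma}

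\begin{proof}
We may take $\cO$ bounded, with no fixed points on its boundary. Approximate $T$
by a map into a finite-dimensional invariant subspace and average over $S^1$.
This reduces the claim to a finite-dimensional space $X_0\oplus X_1$. A small
equivariant perturbation makes $T(x_0+x_1)=T(x_0)$ for small $x_1$. The fixed
points in $X_0$ then contribute $\ind(T|_{X_0},\cO\cap X_0)$. For every large
prime $q$, the group $\Z_q$ acts freely off $X_0$. After a $\Z_q$-equivariant
perturbation, the remaining fixed points are nondegenerate and come in orbits of
$q$ points of equal index. Their total index is divisible by every large prime,
so it is zero.
\end{proof}

\pf{Theorem \ref{degree}} Choose a Morse function $f$ on $\Sigma$ that has a
local maximum at each point of $S$. After multiplying $f$ by a constant and
composing with a diffeomorphism, we may assume that the critical points $p$ are
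the centers of disjoint isothermal disks $B_2^p$, on which
\[
f=f(p)+f_p,\qquad f_p=\pm(\operatorname{Re}z)^2\pm(\operatorname{Im}z)^2.
\]
Take $h_i=e^{Lf}/\rho_i$, and write $M_i$ for the total mass of $\nu_i$. We shall
first choose $L$ large and then $t>0$ small.

\step1 \emph{Removing the normalization.}
Deform $s$ in \eqref{fam} from $0$ to $1/t$. This is admissible by the proof of
Theorem \ref{compact}. Then use the homotopy
\[
t_i=\frac{t\rho_i}{1+\tau tI_i},\qquad 1\ge\tau\ge0,
\]
on the open set where $M_i<\rho_i$ for all $i$. At $\tau=1$ this set is the whole
space. Fix $\eta>0$ smaller than every
$\operatorname{dist}(\rho_i,4\pi\Gamma_i)$. Since $t_i\le t\rho_i$, Lemma
\ref{conc}(a,b) shows that, for small $t$, fixed points in the closure of this
set satisfy $M_i\le\rho_i-\eta$. Then $t_i=t(\rho_i-\tau M_i)\ge t\eta$, and
Lemma \ref{conc}(b,c) gives compactness. So $d_\rho$ is the index, on
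$\{M_i<\rho_i\}$, of the problem
\begin{equation}\label{gel}
U_i=G\nu_i,\qquad\nu_i=t\,e^{Lf}(h_i^*/h_i)\,e^{u_i}.
\end{equation}

\step2 \emph{Splitting into disks.}
Let $\Omega_r$ be the union of the disks $B_r^p$. Identity \eqref{poh} with
$X=\n f$ gives $L\int|\n f|^2d\nu\le C$, with $C$ independent of $L$ and $t$. So
for large $L$ we may restrict \eqref{gel} to
\[
\cO=\{M_i<\rho_i\ \text{for all }i,\ \ \nu(\Sigma\setminus\Omega_{1/2})<1\}.
\]
We perform two homotopies, always defining $\cO$ by the current measures. First
multiply the densities outside $\Omega_1$ by a factor decreasing from $1$ to $0$.
By commutativity we may then work in $C(\overline\Omega_1,\R^N)$. On $B_1^p$ the
density is $t\,g_i|z|^{2\gamma_{pi}}e^{Lf_p}e^{u_i}$, where $\n\log g_i$ is
bounded independently of $L$. Second, deform $\log g_i$ linearly to $0$, and
deform $G$ linearly to the kernel that is $-\frac1{2\pi}\log|x-y|$ on each disk
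and $0$ between different disks.

We check admissibility. Consider a fixed point in the closure of $\cO$ during
either homotopy, with kernel $\cK$. As $\cK$ is bounded below,
$u_i\le2\cK\nu_i+C$. Since $\nu(\Sigma\setminus\Omega_{1/2})\le1<\pi$, Jensen's
inequality bounds $e^{u_i}$ in $L^2$ outside $\Omega_{5/8}$. Hence $U$ is bounded
outside $\Omega_{3/4}$, and the mass there is at most $C_Lt$. Next apply
\eqref{poh} with $X=\zeta\n f_p$, where $\zeta\ge0$ is supported in $B^p_1$ and
equals $1$ on $B^p_{3/4}$. Altogether we obtain
\begin{equation}\label{out}
\nu(\Sigma\setminus\Omega_{1/2})\le C/L+C_Lt<1/2.
\end{equation}
Lemma \ref{conc} applies in $\Omega_1$. It gives compactness for fixed $t$. It
also shows that, as $t\to0$, the mass vector of $B_1^p$ approaches the discrete
set $4\pi(\N^N+\cM(\gamma_p))$. Hence $M_i$ stays away from $\rho_i$, and both
homotopies are admissible.

The final problem is the product of the disk problems
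\begin{equation}\label{disk}
U_i(z)=\frac t{2\pi}\int_{B_1}\log\frac1{|z-y|}\,
|y|^{2\gamma_{pi}}e^{Lf_p(y)}e^{u_i(y)}\,dy ,
\end{equation}
to each of which the same estimates apply. Let $n_p(m)$ be the index of
\eqref{disk} on the set where $\nu(B_1\setminus B_{1/2})<1$ and $M$ lies in a
small fixed ball about $4\pi m$. Put $\cD^p=\sum_mn_p(m)x^m$. By \eqref{out},
additivity and the product formula,
\begin{equation}\label{split}
d_\rho=\sum_{4\pi m_i<\rho_i\ \forall i}[x^m]\prod_p\cD^p ,
\end{equation}
where $[x^m]$ denotes the coefficient of $x^m$. From now on all series are
truncated at a fixed large degree. Only finitely many surfaces, Morse functions
and parameters will occur, so the same $L$ and $t$ serve for all of them.

\step3 \emph{Relations between the factors.}
At a critical point that is not a source, $\cD^p$ is one of three series
$\cD^{\min}$, $\cD^{\rm sad}$, $\cD^{\max}$, according to the Morse index. Apply
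\eqref{split} to the sphere without sources, using Morse functions whose numbers
of minima, saddles and maxima are $(1,0,1)$, $(1,1,2)$ and $(2,1,1)$. The degrees
in all chambers determine the product in \eqref{split}, and they do not depend
on $f$. Therefore
\[
\cD^{\min}\cD^{\max}=\cD^{\min}\cD^{\rm sad}(\cD^{\max})^2
=(\cD^{\min})^2\cD^{\rm sad}\cD^{\max}.
\]
The constant term is the degree for $\rho_i<4\pi$. No atom can form in that
range, so the homotopy $\rho\to0$ shows that this term is $1$. We may therefore
cancel, and we get $\cD^{\min}=\cD^{\max}=(\cD^{\rm sad})^{-1}$. On $\Sigma$ this
gives
\[
\prod_p\cD^p=(\cD^{\max})^{\chi(\Sigma)-|S|}\prod_{p\in S}\cD^p .
\]
It remains to show that $\cD^p=\cD_\mu$ at a maximum with arbitrary strength
$\gamma$.

\step4 \emph{Reduction to shooting.}
At a maximum, \eqref{disk} commutes with rotations. By Lemma \ref{circle} we may
restrict it to radial functions. A radial potential of bounded mass is bounded
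for $|z|\ge1/4$, so the mass outside $B_{1/2}$ is automatically $O(t)$. Using
Lemma \ref{conc} as before, we can deform $L$ to $0$. The map becomes
$T(U)=\cV(U)(1)-\cV(U)$, where
\[
\cV(U)_i(r)=t\int_0^r\log(r/\tau)\,\tau^{2\gamma_i+1}e^{u_i(\tau)}\,d\tau .
\]
Let $U^a$ solve $U+\cV(U)=a\in\R^N$. This is the radial solution of
$-\D U_i=t|z|^{2\gamma_i}e^{u_i}$ with $U(0)=a$. Fixed points of $T$ correspond
to zeros of the shooting map $a\mapsto U^a(1)$.

The derivative $\cV'$ is a Volterra operator, so $I+s\cV'$ is invertible for all
$s\in[0,1]$, and $I+\cV'$ has degree $1$. Moreover,
\[
(I-T')(I+\cV')^{-1}Y=Y-Y(1)+\big((I+\cV')^{-1}Y\big)(1).
\]
This operator differs from the identity by a map into the constants. On the
constants it is the derivative of the shooting map. So a nondegenerate zero of
the shooting map has as its index the sign of the Jacobian.

\step5 \emph{Counting radial solutions.}
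We use the representation of Leznov and Saveliev \cite{LSa}. On the slit plane,
let $g(z)$ solve $g^{-1}g'=\sum z^{\gamma_j}F_j$ with $g(0)=1$, in the simply
connected group of $\mathfrak g$. For $\xi\in\R^N$, put
\[
\Theta_i(\xi,z)=\log|e^{\xi/2}g(z)v_i|^2
=\log\sum_\lambda\kappa_{i\lambda}e^{\lambda(\xi)}|z|^{2(\omega_i-\lambda)(\mu)},
\qquad\kappa_{i\lambda}\ge0 .
\]
The second equality holds because the weight $\lambda$ component of $g(z)v_i$ is
a constant vector times $z^{(\omega_i-\lambda)(\mu)}$.

The Iwasawa decomposition reads $e^{\xi/2}g=k\,e^{\Theta/2}n$. The derivative of
$e^{\xi/2}gv_i$ is $z^{\gamma_i}ke^{\Theta/2}nF_iv_i$. Its component orthogonal
to $e^{\xi/2}gv_i$ has squared length
$|z|^{2\gamma_i}e^{\Theta_i-\alpha_i(\Theta)}$. Hence
$\D\Theta_i=4|z|^{2\gamma_i}e^{-\alpha_i(\Theta)}$. Since $\Theta(\xi,0)=\xi$, we
find
\[
U^a=b-\Theta(b-a,\cdot),\qquad b=\mu_0\log(4/t).
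\]
So we must solve $\Theta(\xi,1)=b$, and the Jacobian of the shooting map is
$\det D_\xi\Theta(\xi,1)$.

We claim that $\kappa_{i,w\omega_i}>0$ for all $w\in W$. The argument is standard
in the theory of opers \cite{Fr}. Let $\dot w$ be a unitary representative of
$w$. On some interval of $z>0$, the curve $y=\dot w^{-1}g(z)$ lies in a single
Bruhat cell $B^-\dot w_1B$. If $y=q_-\dot w_1q$ with $q_-\in B^-$ and $q\in B$,
then
\[
\operatorname{Ad}(q)(y^{-1}y')\in\operatorname{Ad}(\dot w_1^{-1})\mathfrak b^-+\mathfrak b .
\]
Modulo $\mathfrak b$, the left side is a combination of all the $F_j$ with
nonzero coefficients. Hence $w_1\alpha_j>0$ for all $j$, and $w_1=1$. On $B^-B$
we have $\langle yv_i,v_i\rangle\ne0$, which proves the claim.

All weights of $\mathbb V$ lie in the convex hull of $W\omega_i$. So the claim
gives $\Theta(\xi,1)=w\xi+O(1)$, where $w$ is chosen to make $w\xi$ dominant.
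Every solution therefore lies in one of the $|W|$ regions $w\xi=b+O(1)$. In such
a region, all terms of $e^{\Theta_i}$ other than $\lambda=w^{-1}\omega_i$ are
smaller than that term by a factor $O(t)$. Thus
$\Theta(\xi,1)=w\xi+\mathrm{const}+O(t)$ in $C^1$ there. For small $t$, each
region contains exactly one solution. It is nondegenerate with index $\det w$,
and its masses are
\[
M_i=2\pi\,\p_r\Theta_i|_{r=1}=4\pi(\mu-w\mu)_i+O(t).
\]
Hence $\cD^p=\cD_\mu$, and the formula is proved.

If $\gamma_p\in\N^N$, Weyl's character formula for the dual root system shows
that $\cD_{\mu_p}/\cD_{\mu_0}$ has nonnegative coefficients and constant term
$1$. The same holds for $\cD_{\mu_0}^{\chi(\Sigma)}$ when $\chi(\Sigma)\le0$. In
that case $d_\rho\ge1$.\qed

\section{Appendix. Three counterexamples}

In this Appendix $\gamma=0$.

\subsection*{The modulus in (2) is optimal}
We modify an example of Shafrir \cite{Sh}; logarithmic moduli also occur in
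\cite{CLs}. Let $N=1$. Let $\theta$ be a concave modulus of continuity with
$\theta(\e)\ell(\e)\to\infty$ along a sequence $\e\to0$. The functions
\[
w_a(y)=\log\frac{4a^2|y|^{2a-2}}{(1+|y|^{2a})^2}
\]
solve $-\D w=2e^w$ away from $0$. Let $\zeta$ be a radial cutoff supported in
$B_2$ and equal to $1$ on $B_1$. Put $a=1+\theta(\e)$ and
\[
u(z)=\big(\zeta w_1+(1-\zeta)w_a\big)(z/\e)-2\log\e .
\]
Then $h=-\D u/(2e^u)$ equals $1$ outside $\e\le|z|\le2\e$, and
\[
|h(x)-h(y)|\le C\theta(\e)\min\{1,|x-y|/\e\}\le C\theta(|x-y|).
\]
Condition (1) holds, $\cH$ is constant, and $m=1$. Between the radii $\e$ and
$r_0$, the function $U$ decreases by $(2+\theta(\e))\log(1/\e)+O(1)$. The circle
average of any function $\log(\delta^2+|z-p|^2)$ changes by at most
$2\log(r_0/\e)$. So \eqref{prod} fails.

\subsection*{Entire solutions do not suffice}
Take $SU(3)$ and $h_1=h_2=4$. A holomorphic curve $P$ in $\C^3$ with
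$|\det(P,P',P'')|=1$ gives a solution by
\[
e^{-U_1}=|P|^2,\qquad e^{-U_2}=|P\times P'|^2 .
\]
By \cite{JW}, the entire solutions of finite mass are those given by quadratic
curves $P=p_0+p_1z+p_2z^2$. For these, $P\times P'=q_0+q_1z+q_2z^2$, and the
formula for a dual basis gives
\begin{equation}\label{apolar}
p_0\otimes q_2-\tfrac12\,p_1\otimes q_1+p_2\otimes q_0=\det(p_0,p_1,p_2)\,\mathrm{Id}.
\end{equation}

Fix a small $a>0$, and consider the solution given by
\[
\Psi=\big(t(\cos z-\cos a),\ \sin z,\ 1/t\big).
\]
As $t\to\infty$, we have $|\Psi|/t\to|\cos z-\cos a|$ and
$|\Psi\times\Psi'|/t\to|1-\cos a\cos z|$. These limits vanish at $\pm a$ and at
$\pm\sqrt{-1}\,b$ respectively, where $\cos a\cosh b=1$. Since
$\cos a\cosh a<1$, we have $a<b<2a$.

Suppose that, along a sequence $t\to\infty$, this solution stayed at bounded
distance from entire solutions on $B_{3a}$. Their curves would satisfy
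\[
P/t\to(z^2-a^2)v,\qquad (P\times P')/t\to(z^2+b^2)w,\qquad v,w\ne0.
\]
Dividing \eqref{apolar} by $t^2$ would give $(b^2-a^2)\,v\otimes w=0$, which is
false. Now let $a_k\to0$, and let $t_k\to\infty$ fast enough. The resulting
sequence satisfies (1)--(3), blows up only at $0$, and has $m=(2,2)$. On every
fixed disk about $0$, its distance from the set of all entire solutions of
finite mass tends to infinity.

\subsection*{A blow-up value outside the Weyl orbit}
For $SU(8)$ we construct a sequence satisfying (1)--(3), with $h^k\to1$ in $C^1$
and
\[
m=m'+m'',\qquad m'=(3,6,9,6,3,0,0),\qquad m''=(0,0,3,6,9,6,3).
\]
If $m$ were of the form $\mu_0-w\mu_0$, the numbers $i+m_i-m_{i-1}$, with
$m_0=m_8=0$, would be a permutation of $1,\dots,8$. They are $4,5,9,4,5,0,4,5$.

\step1 For distinct points $p_{il}$, $1\le l\le m_i$, define the forces
\[
\Phi_{il}=\sum_{(j,l')\ne(i,l)}\frac{a_{ij}}{p_{il}-p_{jl'}}.
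\]
We find configurations arbitrarily near $0$ with arbitrarily small forces, using
the Wronskian construction of \cite{MV}.

Let $f_1,\dots,f_6$ be a basis of the polynomials of degree at most $5$. Put
$y_0=1$ and $y_i=\operatorname{Wr}(f_1,\dots,f_i)$, so that $y_6$ is constant.
At a fixed $z$, the numbers $y_i(z)$ and $y_i'(z)$, $1\le i\le5$, are distinct
minors of the matrix of derivatives. The vanishing of two of them is a condition
of codimension two. So for a generic basis, all zeros of $y_1,\dots,y_5$ are
simple and distinct. With
$\tilde y_i=\operatorname{Wr}(f_1,\dots,f_{i-1},f_{i+1})$, we have
$(\tilde y_i/y_i)'=y_{i-1}y_{i+1}/y_i^2$. The right side thus has no residues.
This says that all forces vanish for the configuration of zeros, with the Cartan
matrix $A_5$.

The basis
\[
z^3+k_1z^4,\quad z^4+k_2z^5,\quad z^5,\quad 1+k_4z,\quad z+k_5z^2,\quad z^2
\]
gives $y_i=\mathrm{const}\cdot z^{n_i}(1+b_iz+O(z^2))$ with $n=(3,6,9,6,3)$.
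Here $b_3=0$, and the other $b_i$ are nonzero multiples of $k_i$. Perturb it to
a generic basis and keep only the $n_i$ zeros of $y_i$ near $0$. As the
perturbation tends to zero, the forces within this cluster tend to
$-(A_5b)_i$. Since $A_5n=(0,0,6,0,0)$, the vector $A_5b$ can be any vector with
$n\cdot A_5b=0$.

Place one such cluster at $0$, in the components $1,\dots,5$, and another at
$\delta>0$, in the components $3,\dots,7$. In the limit they exert on each other
the forces $-(Am'')_i/\delta$ and $(Am')_i/\delta$. Because $m'\cdot Am''=0$,
both can be cancelled by the choice of $b$ in each cluster. As $\delta$ is
arbitrary, this gives the required configurations.

\step2 Fix such a configuration. Near $p_{il}$, write
\[
\prod_{j,l'}|z-p_{jl'}|^{-2a_{ij}}=\kappa_{il}|z-p_{il}|^{-4}e^{-\psi_{il}},
\qquad\psi_{il}(p_{il})=0 .
\]
Then $|\n\psi_{il}(p_{il})|=2|\Phi_{il}|$. With cutoffs of small support we
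obtain a smooth $h_i^0$, close to $1$ in $C^1$, that equals $e^{\psi_{il}}$ near
each $p_{il}$. For small $t>0$, put
\[
\hat U_i=-\sum_l\log\big(t\kappa_{il}/4+|z-p_{il}|^2\big),\qquad
\nu_i=t\,h_i^0e^{(A\hat U)_i}.
\]
Near $p_{il}$ we have
$\nu_i=(1+O(t))\,t\kappa_{il}(t\kappa_{il}/4+|z-p_{il}|^2)^{-2}$. Away from these
points, $\nu_i$ and $\D\hat U_i$ are $O(t)$. So
\[
|\nu_i+\D\hat U_i|\le Ct(1+|\D\hat U_i|),
\]
and the left side is $O(t^{1/3})$ in $L^3(B_2)$. The Dirichlet potential $\eta_i$
of $\nu_i+\D\hat U_i$ therefore tends to $0$ in $C^1$ as $t\to0$. The function
$U=\hat U+\eta+\mu_0\log t$ gives a solution of \eqref{toda} with
$h_i=h_i^0e^{-(A\eta)_i}$, and $\nu_i\rightharpoonup4\pi\sum_l\delta_{p_{il}}$.
A diagonal sequence has all the stated properties.

\end{document}
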